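\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{Rem}{Remark}
\newtheorem{lem}{Lemma}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Hamb}{\overline{\mathrm{Ham}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fp}{\mathbf{F}_{p}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{\bf Hamiltonian Homeomorphisms of Finite Order\\ and the Quantum Differential Equation Modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the group of Hamiltonian homeomorphisms is torsion-free for closed symplectic Calabi--Yau manifolds, for semipositive negative monotone manifolds, and for monotone manifolds that are not uniruled. For these manifolds, this answers a question of Atallah and Shelukhin. By reducing Givental's differential equation modulo a small prime, we also show that a smooth projective hypersurface has a non-trivial Hamiltonian diffeomorphism of finite order if and only if its degree is at most two.
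\end{abstract}

\section{Introduction}
The subject of this paper is the equation
\begin{equation}
\phi^{p}=\id,\qquad \phi\neq\id,
\label{tor}
\end{equation}
where $p$ is a prime and $\phi$ is a Hamiltonian homeomorphism of a closed connected symplectic manifold $(M^{2n},\omega)$, that is, a homeomorphism which is a uniform limit of Hamiltonian diffeomorphisms. We write $\Ham(M)\subset\Hamb(M)$ for the groups of Hamiltonian diffeomorphisms and homeomorphisms.

Polterovich \cite{P} proved that (\ref{tor}) has no solution in $\Ham(M)$ if $M$ is symplectically aspherical. Atallah and Shelukhin \cite{AS} extended this to Calabi--Yau manifolds, negative monotone manifolds, and monotone manifolds that are not uniruled. Recently, Bai, Shelukhin, Wilkins and Xu \cite{BSWX} extended it to all non-uniruled manifolds. In the introduction of \cite{AS}, the authors ask whether their results hold for Hamiltonian homeomorphisms. They name two obstacles: there is no linearization at a fixed point, and Smith theory in filtered Floer homology is not $C^{0}$-stable. The closest earlier work on homeomorphisms is Shelukhin's paper on the symplectic Hilbert--Smith conjecture \cite{S3}, which treats aspherical manifolds.

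We answer the question for all the manifolds of \cite{AS}, except for negative monotone ones of minimal Chern number less than $n-2$. Our proof never looks at the fixed points of $\phi$. It rests on the inequality
\begin{equation}
c(\mu,H^{(p)})\leq p\cdot c(\mu,H)+2n(p-1)\cdot\beta(H^{(p)}),
\label{key}
\end{equation}
where $c(\mu,\cdot)$ is the spectral invariant of the point class and $\beta$ is the boundary depth. It holds whenever the quantum Steenrod power of $\mu$ is undeformed. Comparisons of this type for pseudo-rotations, where $\beta=0$, are due to \cite{S2} and \cite{CGG}, and the idea of applying power operations and barcodes to homeomorphisms is due to \cite{S3}. To use (\ref{key}), we have to show that $\beta$ is $C^{0}$-continuous at the identity. This is known for aspherical manifolds \cite{BHS} and negative monotone ones \cite{Ka}. Starting from the construction of \cite{BHS}, we prove it for all Calabi--Yau and all positive monotone manifolds.

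Our second result concerns Fano hypersurfaces. They are uniruled, so the results above do not apply as they stand. Lindsay \cite{Li} excluded Hamiltonian circle actions on complete intersections under assumptions on the fixed set. Seidel and Wilkins \cite{SW} found that the quantum Steenrod square of the point class of the cubic surface is undeformed. We show that the same happens for every Fano hypersurface of degree $d\geq 3$, at every prime $p<d$ that does not divide $d$. A theorem of \cite{AS}, \cite{BSWX} then excludes diffeomorphisms of every prime order except $p$, and (\ref{key}) excludes the order $p$.

The plan of the paper is the following. Section 2 fixes the notation, lists the results from Floer theory that we use, and states the theorems. Section 3 proves (\ref{key}), the $C^{0}$-estimates and the theorem on homeomorphisms. Section 4 deals with Fano complete intersections.

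\section{Spectral Invariants and Quantum Steenrod Powers}
\subsection{Notation}
\begin{defi}
We call $M$ admissible if one of the following holds on $\pi_{2}(M)$.

{\rm (CY)} $c_{1}=0$.

{\rm (M)} $[\omega]=2\lambda c_{1}$ with $\lambda\in\mathbf{R}$. If $\lambda<0$, we require the minimal Chern number to be at least $n-2$.
\end{defi}
No rationality of $[\omega]$ is assumed in (CY). Admissible manifolds are semipositive, and we use Floer theory with coefficients in $\Fp$.

Let $\Lambda$ be the Novikov ring of $\pi_{2}(M)/(\ker\omega\cap\ker c_{1})$. Its degree zero part $\Lambda^{0}$ is a field. We write $QH=H^{*}(M;\Fp)\otimes\Lambda$ for quantum cohomology, $*$ for its product, and $\mu\in H^{2n}(M;\Fp)$ for the class dual to a point.

A Hamiltonian $H=H_{s}$ $(s\in\mathbf{R}/\mathbf{Z})$ has time-one map $\phi_{H}$. We put $\bar{H}_{s}=-H_{1-s}$ and $H^{(k)}_{s}=kH_{ks}$, and we denote by $H\#K$ the concatenation with time-one map $\phi_{H}\phi_{K}$. For non-degenerate $H$, the Floer complex $(CF(H),\partial)$ is generated by capped contractible orbits, with action $\A=\int H-\int\omega$. The action of a chain is the largest action of its terms. The differential lowers the action and raises the degree by one. A critical point $z$ of a small Morse function $F$ has degree $|z|$, the Morse index of $-F$. Recapping by a class $A$ adds $-\omega(A)$ to the action and $2c_{1}(A)$ to the degree.

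We identify the cohomology of $CF(H)$ with $QH$ by the PSS isomorphism. For $0\neq a\in QH$, the spectral invariant $c(a,H)$ is the infimum of the actions of the cycles that represent $a$. For $0\neq u\in\Lambda^{0}$ we have $c(ua,H)=c(a,H)+\nu(u)$, where $\nu(u)$ is the largest value of $-\omega(A)$ among the terms of $u$. The boundary depth $\beta(H)$ is the infimum of the numbers $b\geq0$ such that every boundary $z$ has a primitive of action at most $\A(z)+b$. Finally, we put
\begin{equation}
\gamma(H):=c(1,H)+c(1,\bar{H}),\qquad
\eta(H):=-c(\mu,H)-c(\mu,\bar{H}).
\end{equation}

\subsection{Overview of the Known Results}
The following properties are standard. See \cite[Chapter 12]{MS} and the references given with each item.
\begin{itemize}
\item[(F1)] $c(a,H)-c(a,K)\leq\int\max(H_{s}-K_{s})ds$, so $c$ extends to all Hamiltonians. It depends only on the mean value of $H$ and on the homotopy class of the path generated by $H$. If $H$ is non-degenerate and $a$ is homogeneous, $c(a,H)$ is the action of a capped orbit of the same degree as $a$ \cite{U1}.
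\item[(F2)] $c(a*b,H\#K)\leq c(a,H)+c(b,K)$ and $c(1,0)=c(\mu,0)=0$. If $f$ is a Morse function, then $c(\mu,\delta f)=\delta\min f$ for small $\delta>0$.
\item[(F3)] $-c(\mu,\bar{H})=\inf_{b}c(b,H)$. Here $b$ runs over the classes of degree zero whose coefficient $b_{0}\in\Lambda^{0}$ of $1$ has non-zero constant term \cite{U2}.
\item[(F4)] $\beta(H)=\beta(\bar{H})\leq\gamma(H)$. Concatenation with $K$ changes $\beta$ and $\gamma$ by at most the Hofer length $\int(\max K_{s}-\min K_{s})ds$, and $\beta$ also extends to all Hamiltonians \cite{U3}, \cite{KS}.
\item[(F5)] On $M\times M$ we have $\gamma(H\oplus\bar{H})=2\gamma(H)$ and $\beta(H\oplus\bar{H})\geq\beta(H)$. These are algebraic consequences of the K\"unneth formula \cite{EP}, \cite{U3}.
\item[(F6)] For non-degenerate $H$, the total length $\beta_{\rm tot}$ of the finite bars satisfies $\beta\leq\beta_{\rm tot}\leq\beta\cdot\#\mathrm{Fix}(\phi_{H})$. On a positive monotone manifold, $p\cdot\beta_{\rm tot}(H)\leq\beta_{\rm tot}(H^{(p)})$ if $\phi_{H}^{p}$ has finitely many fixed points \cite[Theorem D]{S1}.
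\end{itemize}
If $\lambda<0$, the product $M\times M$ need not be semipositive. However, simple spheres in $M$ then have expected dimension at most $2n-6-2(n-2)<0$. Hence a generic $J$, and with it $J\times J$, has no non-constant spheres, and classical Floer theory applies to $M\times M$. In this case we use on $M\times M$ only (F1) and the statements about $\gamma$ in (F4) and (F5).

Next we recall the equivariant theory. The ring $H^{*}(B\mathbf{Z}/p;\Fp)$ has the basis $\tau_{2i}=t^{i}$, $\tau_{2i+1}=t^{i}\theta$, where $|t|=2$ and $|\theta|=1$. We call $k$ the weight of $\tau_{k}$. Let $QSt$ be the quantum Steenrod $p$-th power, normalized as in \cite{SW}. The classical part of $QSt(\mu)$ is $(-1)^{n}t^{N}\mu$, where
\[
N:=n(p-1).
\]
Suppose that $H^{(p)}$ is non-degenerate. We need the following three facts.
\begin{itemize}
\item[(E1)] The equivariant Floer complex $C_{eq}=\prod_{k\geq0}CF(H^{(p)})\tau_{k}$ has a differential $\partial_{eq}$ which does not increase the action, and $\partial_{eq}(z\tau_{k})=(\partial z)\tau_{k}+(\mbox{higher weights})$.
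\item[(E2)] The equivariant inverse PSS map gives a chain map $S:C_{eq}\to\prod_{k\geq0}QH\,\tau_{k}$, where the target has zero differential. It does not lower weights, and $S(z\tau_{k})=[z]\tau_{k}+(\mbox{higher weights})$ if $\partial z=0$.
\item[(E3)] Let $z\in CF(H)$ represent $\mu$ and let $\ep>0$. The equivariant pair-of-pants product sends $z^{\otimes p}$ to a $\partial_{eq}$-cycle $Z$ with $S(Z)=QSt(\mu)$. It can be chosen so that the components of $Z$ of weight at most $2N$ have action at most $p\A(z)+\ep$.
\end{itemize}
The complex and the product were introduced in \cite{Se} and \cite{SZ}, and extended to monotone and semipositive manifolds in \cite{S1} and \cite{Su}. The comparison with $QSt$, obtained by capping off the $p+1$ ends of the pants, is due to \cite{W} for $p=2$. For all primes, including the action estimates, see \cite[Theorems H--J and Section 1.3]{BX} and \cite[Section 2]{BSWX}, where the action has the opposite sign.

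We also use the following result on smooth maps.
\begin{itemize}
\item[(T)] If $\Ham(M)$ has an element of prime order $p'\neq p$, then $QSt(\mu)\neq(-1)^{n}t^{N}\mu$. See \cite{AS} and \cite[Theorem 1.3]{BSWX}.
\end{itemize}

\subsection{Statement of the Theorems}
\begin{defi}
We say that the point class of $M$ is classical modulo $p$ if
\begin{equation}
a*\mu=0\quad\mbox{for all }a\in H^{>0}(M;\Fp),\qquad
QSt(\mu)=(-1)^{n}t^{N}\mu.
\label{cl}
\end{equation}
\end{defi}
\begin{theorem}\label{main}
Let $M$ be admissible. If its point class is classical modulo $p$, then $\Hamb(M)$ has no element of order $p$.
\end{theorem}
Recall that $M$ is geometrically uniruled if, for every compatible $J$, every point lies on a non-constant $J$-holomorphic sphere. If $M$ is not geometrically uniruled, Gromov compactness gives (\ref{cl}) for every $p$ (see \cite{AS}). This applies when $\lambda\leq0$, since a generic $J$ has no spheres. It also applies in the case (CY), since the spheres of a generic $J$ sweep out a set of codimension at least four. A non-trivial element of finite order has a power of prime order, so we obtain:
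\begin{cor}\label{free}
The group $\Hamb(M)$ is torsion-free if $M$ is Calabi--Yau, if $\omega$ vanishes on $\pi_{2}(M)$, if $M$ is negative monotone of minimal Chern number at least $n-2$, or if $M$ is positive monotone and not geometrically uniruled.
\end{cor}
\begin{Rem}
Every non-trivial compact Lie group has torsion. Granting the proof of the Hilbert--Smith conjecture in the preprint \cite{OA}, it follows that the groups in Corollary \ref{free} have no non-trivial compact subgroup. We do not use this below.
\end{Rem}
Complete intersections will carry the Fubini--Study form.
\begin{theorem}\label{ci}
Let $X$ be a smooth Fano complete intersection of dimension $n\geq2$ and multidegree $(d_{1},\cdots,d_{l})$. Let $p$ be a prime with $p<\max d_{i}$ and $p\nmid d_{1}\cdots d_{l}$. Then the point class of $X$ is classical modulo $p$. Consequently, $\Hamb(X)$ has no element of order $p$, and $\Ham(X)$ is torsion-free.
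\end{theorem}
\begin{theorem}\label{hyp}
Let $X\subset\mathbf{P}^{n+1}$ $(n\geq1)$ be a smooth hypersurface of degree $d$. Then $\Ham(X)$ is torsion-free if and only if $d\geq3$.
\end{theorem}
In particular, for $n\geq2$ and $d\geq3$, every finite group of symplectomorphisms of $X$ injects into the symplectic mapping class group. For Fano $X$, we do not exclude homeomorphisms of prime orders other than those in Theorem \ref{ci}.

\section{Hamiltonian Homeomorphisms of Finite Order}
Throughout this section $M$ is admissible.
\subsection{Iteration and Displacement}
\begin{prop}\label{iter}
Assume (\ref{cl}), and let $H^{(p)}$ be non-degenerate. Then (\ref{key}) holds, and
\begin{equation}
\eta(H^{(p)})\geq p\cdot\eta(H)-4N\beta(H^{(p)}).
\label{eta}
\end{equation}
\end{prop}
{\it proof)}
Fix $\ep>0$ and put $b=\beta(H^{(p)})+\ep$. By (E3), there is a $\partial_{eq}$-cycle $Z=\sum Z_{k}\tau_{k}$ with
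\[
S(Z)=(-1)^{n}\mu\,\tau_{2N},\qquad
\A(Z_{k})\leq L:=p\cdot c(\mu,H)+\ep\quad(k\leq2N).
\]
We remove the components of weight less than $2N$ one at a time. Let $k<2N$. Suppose that $Z_{0}=\cdots=Z_{k-1}=0$ and that $Z_{k},\cdots,Z_{2N}$ have action at most $L+kb$. By (E1), $Z_{k}$ is a $\partial$-cycle. By (E2), its class is the coefficient of $\tau_{k}$ in $S(Z)$, which is zero. Hence $Z_{k}=\partial Y$ with $\A(Y)\leq L+(k+1)b$. Replacing $Z$ by $Z-\partial_{eq}(Y\tau_{k})$ leaves $S(Z)$ unchanged and gives the same situation for $k+1$.

After $2N$ steps, $Z_{2N}$ is a $\partial$-cycle of action at most $L+2Nb$, and it represents $(-1)^{n}\mu$ by (E2). Letting $\ep\to0$ gives (\ref{key}). Adding the inequalities (\ref{key}) for $H$ and $\bar{H}$, and using (F4), gives (\ref{eta}). Q.E.D.

\medskip
The next lemma combines Ostrover's displacement argument \cite{Os} with the first condition in (\ref{cl}). McDuff \cite{Mc} used that condition in a similar way.
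\begin{lem}\label{disp}
We always have $\eta(H)\leq\gamma(H)$. If (\ref{cl}) holds, then for each open ball $U\subset M$ there is $e>0$ such that $\eta(H)\geq e$ for all non-degenerate $H$ with $\phi_{H}(U)\cap U=\emptyset$.
\end{lem}
{\it proof)}
We have $0=c(\mu,H\#\bar{H})\leq c(\mu,H)+c(1,\bar{H})$. Adding the same inequality for $\bar{H}$ gives the first claim.

Choose a Morse function $f$ which is positive outside $U$ and has $\min f<0$. Choose $\delta$ as in (F2), and a function $F\leq\delta f$ with compact support in $U$. Then $e:=-c(\mu,F)>0$.

Suppose that $\phi_{H}$ displaces $U$. The Hamiltonians $H\#\rho F$ $(0\leq\rho\leq1)$ are non-degenerate, and they have the same fixed points and the same countable set of actions. By (F1), $c(\mu,H\#F)=c(\mu,H)$. If $b$ is as in (F3), then $b*\mu=b_{0}\mu$ by (\ref{cl}), and $\nu(b_{0})\geq0$. Therefore
\[
c(\mu,H)=c(\mu,H\#F)\leq c(b*\mu,H\#F)\leq c(b,H)-e.
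\]
Taking the infimum over $b$, we obtain $\eta(H)\geq e$. Q.E.D.

\subsection{Hamiltonian Diffeomorphisms Close to the Identity}
The following proposition does not require (\ref{cl}).
\begin{prop}\label{cont}
Let $K_{j}$ be Hamiltonians on $M$ whose time-one maps $\psi_{j}$ converge uniformly to the identity. Then
\[
\lim_{j\to\infty}\beta(K_{j})=0,\qquad\limsup_{j\to\infty}\gamma(K_{j})\leq C,
\]
where $C=0$ in the case {\rm (CY)} and $C=4n\max(\lambda,0)$ in the case {\rm (M)}.
\end{prop}
We begin with a reduction that is common to both cases. It follows Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}. Put $W=M\times M$. Fix $\ep>0$ and a power $m\geq2$ of $p$.

Let $\sigma$ be the exchange of the two factors of $W$. In product Darboux coordinates around a point $o$ of the diagonal, $\sigma$ is a unitary map, hence the time-one map of a quadratic Hamiltonian. Cutting this Hamiltonian off in a small ball, we obtain $\chi\in\Ham(W)$ which equals $\sigma$ near $o$ and is generated with Hofer length at most $\ep/2$. Put
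\[
f_{j}=(\psi_{j}\times\id)\,\chi\,(\psi_{j}\times\id)^{-1}\chi^{-1},\qquad
g_{j}=f_{j}^{-1}\circ(\psi_{j}\times\psi_{j}^{-1}).
\]
Both sequences converge uniformly to the identity. There is a fixed open ball $B$ around $o$ on which $f_{j}=\psi_{j}\times\psi_{j}^{-1}$ for large $j$, so that $g_{j}|_{B}=\id$. The map $f_{j}$ is generated with Hofer length at most $\ep$. By (F4) and (F5), $g_{j}$ is therefore generated by a Hamiltonian $G_{j}$ with
\begin{equation}
2\gamma(K_{j})\leq\gamma(G_{j})+\ep,\qquad\beta(K_{j})\leq\beta(G_{j})+\ep.
\label{red}
\end{equation}

Fix once and for all a Morse function on $W$ with exactly one local maximum, and let $n_{0}$ be its number of critical points. Composing it with a diffeomorphism, we move all the critical points into $B$. Rescaling it, we obtain a function $F$ such that $m(\max F-\min F)\leq\ep$ and $mF$ is $C^{2}$-small. Then the fixed points of $\phi_{F}^{k}$ $(1\leq k\leq m)$ are the critical points of $F$, and they are non-degenerate.

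The maps $(g_{j}\phi_{F})^{k}$ converge uniformly to $\phi_{F}^{k}$, and they coincide with it on a fixed neighborhood of the critical points. Hence, for large $j$ and $1\leq k\leq m$, they have no other fixed points. The same is true of $\phi_{F}g_{j}^{-1}$. We fix such a $j$ and write $G=G_{j}$, $g=g_{j}$ and $E=G\#F$.

The orbits of $G$ through the points of $B$ form a continuous family of loops. They are contractible, because $CF(E)\neq0$. We cap them continuously over $B$. Their action and the Maslov index of the linearized flow are then constant on $B$. It follows that there are constants $\alpha\in\mathbf{R}$ and $v\in\mathbf{Z}$ such that the generators of $CF(E^{(k)})$ $(1\leq k\leq m)$ are the pairs $(z,A)$ of a critical point and a recapping, with
\begin{equation}
\A(z,A)=k\alpha+kF(z)-\omega(A),\qquad
\deg(z,A)=2kv+|z|+2c_{1}(A).
\label{gen}
\end{equation}
Here $0\leq|z|\leq4n$.

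\subsection{Monotone Case}
{\it proof of Proposition \ref{cont} in the case {\rm (M)})}
We first bound $\gamma$ by comparing actions and degrees, as in \cite{Ka}. By (F1), $c(1,E^{(k)})$ is the action of a generator $(z,A)$ of degree $0$. Reversing an orbit changes the sign of the action and replaces the degree $i$ by $4n-i$. Hence $-c(1,\bar{E}^{(k)})$ is the action of a generator $(z',A')$ of $CF(E^{(k)})$ of degree $4n$. From (\ref{gen}) and $\omega=2\lambda c_{1}$, we obtain
\begin{equation}
\gamma(E^{(k)})=kF(z)-kF(z')+\lambda(4n+|z|-|z'|)\leq\ep+2C\qquad(1\leq k\leq m).
\label{gb}
\end{equation}
With $k=1$, (F4) and (\ref{red}) give $2\gamma(K_{j})\leq3\ep+2C$. This proves the claim on $\gamma$. If $\lambda\leq0$, the claim on $\beta$ follows from $\beta\leq\gamma$.

Let $\lambda>0$. We apply (F6) successively to $E,E^{(p)},\cdots,E^{(m/p)}$, and then use (F4) and (\ref{gb}) with $k=m$:
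\[
m\,\beta(E)\leq m\,\beta_{\rm tot}(E)\leq\beta_{\rm tot}(E^{(m)})\leq n_{0}\,\gamma(E^{(m)})\leq n_{0}(\ep+2C).
\]
Hence $\limsup\beta(K_{j})\leq2\ep+n_{0}(\ep+2C)/m$. Since $n_{0}$ depends on neither $\ep$ nor $m$, the right-hand side can be made arbitrarily small. Q.E.D.

\subsection{Calabi--Yau Case}
Here the degree gives no control of $\omega(A)$, and the periods of $\omega$ may be dense. We use instead the product at a local maximum, which is familiar from local Floer homology (see \cite{Ci}).

\medskip\noindent
{\it proof of Proposition \ref{cont} in the case {\rm (CY)})}
Now $\Lambda=\Lambda^{0}$, and $CF(E)$ lies in degrees $2v,\cdots,2v+4n$. Its cohomology is non-zero in degrees $0$ and $4n$, so $v=0$. Let $z_{0}$ be the maximum of $F$, and put $x=(z_{0},0)$. The degree zero part of $CF(E)$ is $\Lambda x$, and there is nothing in negative degrees. Hence $x$ is a cycle, $[x]=a\cdot1$ with $0\neq a\in\Lambda$, and $c(1,E)=\A(x)-\nu(a)$.

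The same argument applies to $E'=F\#\bar{G}$ and to $2F$. It gives generators $x'$ and $x''$ at $z_{0}$ with $[x']=a'\cdot1$ and
\[
\A(x)=\alpha+F(z_{0}),\qquad\A(x')=-\alpha+F(z_{0}),\qquad\A(x'')=2F(z_{0}).
\]
We claim that the pair-of-pants product $CF(E')\otimes CF(E)\to CF(2F)$ satisfies
\begin{equation}
x'*x=u\,x'',\qquad 0\neq u\in\Lambda,\qquad\nu(u)=0.
\label{unit}
\end{equation}

The Hamiltonians $E'\#E$ and $2F$ generate homotopic paths and have the same mean value. Hence the trivial $W$-bundle over the pair of pants has a flat Hamiltonian connection with the prescribed ends. For this connection, the energy of a solution equals its loss of action. The holonomy is generated by $g\phi_{F}$ and $\phi_{F}g^{-1}$, both of which equal $\phi_{F}$ near $z_{0}$. Thus $z_{0}$ extends to a horizontal section. It is the only solution of zero energy with inputs $x'$ and $x$, and its output is $x''$.

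This solution has index zero, because all three degrees vanish. Its linearized equation is Floer's equation for a flat linear symplectic connection. By the energy identity, a decaying solution of the linearized equation is horizontal, and therefore zero. So the horizontal section is regular.

Now perturb the data to achieve transversality everywhere. If the perturbations and the energies of a sequence of solutions with inputs $x',x$ tend to zero, there is no breaking or bubbling, and the solutions converge to the horizontal section. By the implicit function theorem, there is thus $\hbar>0$ such that, for all small perturbations, exactly one solution with these inputs has energy less than $\hbar$. It contributes $\pm x''$. If the perturbed curvature is small enough, all the other solutions lose at least $\hbar/2$ of action. The product has degree zero, so it is a multiple of $x''$, and (\ref{unit}) follows.

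By (\ref{unit}), the cycle $ux''$ represents $aa'\cdot1$. Therefore
\[
c(1,E)+c(1,E')=\A(x'')-\nu(aa')=c(1,2F)\leq2\max F.
\]
By (F1), $c(1,G)\leq c(1,E)-\min F$ and $c(1,\bar{G})\leq c(1,E')-\min F$. Hence $\gamma(G)\leq\ep$. By (\ref{red}) and (F4), we obtain $\beta(K_{j})\leq\gamma(K_{j})\leq\ep$ for large $j$. Q.E.D.

\medskip\noindent
{\bf Proof of Theorem \ref{main})}
Suppose that $\phi\in\Hamb(M)$ satisfies (\ref{tor}). Choose Hamiltonians $H_{j}$ with $\phi_{H_{j}}\to\phi$ uniformly. After a small perturbation, all their iterates are non-degenerate. Since $\phi\neq\id$, there is a ball $U$ whose closure is displaced by $\phi$, and hence by $\phi_{H_{j}}$ for large $j$. Lemma \ref{disp} gives $\eta(H_{j})\geq e>0$.

Fix $k\geq1$. Iterating (\ref{eta}), we obtain
\[
\gamma(H_{j}^{(p^{k})})\geq\eta(H_{j}^{(p^{k})})\geq p^{k}e-4N\sum_{i=1}^{k}p^{k-i}\beta(H_{j}^{(p^{i})}).
\]
For each $i\geq1$, the time-one maps of $H_{j}^{(p^{i})}$ converge uniformly to $\phi^{p^{i}}=\id$. Letting $j\to\infty$ and applying Proposition \ref{cont}, we find $C\geq p^{k}e$. This is false for large $k$. Q.E.D.

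\section{Extension to Fano Complete Intersections}
\subsection{The Differential Equation Modulo $p$}
Let $X$ and $p$ be as in Theorem \ref{ci}, and let $h$ be the hyperplane class. We put
\[
r=n+1-\sum_{i}(d_{i}-1),\qquad D=\prod_{i}d_{i},\qquad\kappa=\prod_{i}d_{i}^{d_{i}}.
\]
Then $c_{1}(X)=rh$ with $1\leq r\leq n-1$, and $h^{n}=D\mu$. The Novikov variable $q$ counts the degree of curves, and $|q|=2r$.

The integral cohomology of $X$ is torsion-free. Since $p\nmid D$, we have an orthogonal splitting $H^{*}(X;\mathbf{Z}_{(p)})=V\oplus V^{\perp}$, where $V$ is spanned by $1,h,\cdots,h^{n}$ and $V^{\perp}\subset H^{n}$. By Picard--Lefschetz theory, $V$ is the monodromy invariant part, and the monodromy acts irreducibly on $V^{\perp}\otimes\mathbf{C}$. The operator $h*$ is self-adjoint and commutes with the monodromy. Hence it preserves $V[q]$, and it acts on $V^{\perp}[q]$ as a scalar $\xi\in\mathbf{Z}_{(p)}[q]$.

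Let $\nabla=tq\partial_{q}+h*$ be the quantum connection. For every polynomial $f$, we have
\begin{equation}
f(\nabla)\circ q=q\circ f(\nabla+t).
\label{shift}
\end{equation}
\begin{theorem}{\bf (Givental \cite{Gi})}
If $r\geq2$, then
\begin{equation}
\nabla^{n+1}1=q\,Q(\nabla)1,\qquad Q(x):=D\prod_{i=1}^{l}\prod_{j=1}^{d_{i}-1}(d_{i}x+jt).
\label{ode}
\end{equation}
If $r=1$, the same holds with $\nabla+(\prod_{i}d_{i}!)\,q$ in place of $\nabla$.
\end{theorem}
From now on everything is reduced modulo $p$. Since $p$ divides $\prod d_{i}!$, (\ref{ode}) then holds for all $r$. Put
\[
b(x)=\prod_{i=0}^{p-2}(x-it),\qquad
y(x)=x^{p}-t^{p-1}x=(x+t)\,b(x)=x\,b(x-t).
\]
The polynomial $Q$ has leading coefficient $\kappa$, and all its roots lie in $\Fp t$. If $d_{i}>p$, the factors with $j=1,\cdots,p$ supply every element of $\Fp t$ as a root. Hence $Q=yR$ for a polynomial $R$ of degree $n+1-r-p$, and
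\begin{equation}
\prod_{i=0}^{p-1}R(x+it)=\kappa\,y(x)^{n+1-r-p}.
\label{norm}
\end{equation}

As in Jinzenji \cite[Corollary 1]{J}, we read the structure constants of $h*$ from the operator in (\ref{ode}), without using its solutions. The recursion in \cite{J} divides by the degree of the curves. In characteristic $p$ we use the divisor axiom in its place.
\begin{lem}\label{flat}
Modulo $p$, we have
\begin{equation}
h^{n}=\nabla^{n}1-q\,b(\nabla)R(\nabla)1,\qquad\nabla h^{n}=0.
\label{pt}
\end{equation}
Moreover, $a*h^{n}=0$ for all $a\in H^{>0}(X;\Fp)$.
\end{lem}
{\it proof)}
Put $w=\nabla^{n}1-q\,b(\nabla)R(\nabla)1$. It is homogeneous of degree $2n$, and it equals $h^{n}$ at $q=0$. By (\ref{shift}) and (\ref{ode}), $\nabla w=0$. Write $w=\sum_{k=0}^{K}t^{k}w_{k}$ with $w_{k}\in V[q]$ and $w_{K}\neq0$, and put $w_{-1}=0$. The coefficients of $t^{K+1}$ and $t^{K}$ in $\nabla w$ give
\[
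q\partial_{q}w_{K}=0,\qquad q\partial_{q}w_{K-1}+h*w_{K}=0.
\]
The first equation says that $w_{K}\in V[q^{p}]$. In the second equation, we keep only the powers of $q$ whose exponent is divisible by $p$. The term $q\partial_{q}w_{K-1}$ contributes nothing.

For a curve class $A\neq0$, the divisor axiom gives $\langle h,a,a'\rangle_{A}=(h\cdot A)\langle a,a'\rangle_{A}$. On a monotone manifold, the two-point invariants of integral classes are integers \cite[Chapter 7]{MS}. So the coefficient of $q^{i}$ in $h*$ vanishes modulo $p$ whenever $i$ is a positive multiple of $p$. What remains of the second equation is $h\cup w_{K}=0$. Thus $w_{K}\in\Fp[q]\,h^{n}$. Since $w_{K}$ has degree $2n-2K$, we obtain $K=0$ and $w=h^{n}$. This proves (\ref{pt}).

Setting $t=0$ in (\ref{pt}), we obtain
\begin{equation}
h^{n}=P(h*)1,\qquad h*h^{n}=0,\qquad P(x):=x^{n}-\kappa qx^{n-r}.
\label{poly}
\end{equation}
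If $0\neq a\in V^{\perp}$, then $h^{n}*a=P(\xi)a$ and $\xi P(\xi)=0$. Since $P(0)=0$, it follows that $P(\xi)=0$. If $1\leq j\leq n$, we can write $h^{j}=P_{j}(h*)1$ for a polynomial $P_{j}$ over $\Fp[q]$, and then $h^{j}*h^{n}=P_{j}(0)h^{n}$. Integrating over $X$ gives $D\cdot P_{j}(0)=\int_{X}h^{j}\cup h^{n}=0$. Q.E.D.

\medskip\noindent
{\bf Example}\\
For the quintic in $\mathbf{P}^{6}$, the structure constants listed in \cite{J} give
\[
h*h^{5}=120\,q\,h^{4}+211200\,q^{2}h^{2}+31320000\,q^{3}.
\]
This vanishes modulo $2$ and modulo $3$, in agreement with Lemma \ref{flat}.

\subsection{The Quantum Steenrod Power of the Point Class}
\begin{theorem}{\bf (Seidel--Wilkins \cite{SW})}
For classes $a$ of even degree, there are $\Fp[q,t,\theta]$-linear endomorphisms $\Sigma_{a}$ of $H^{*}(X;\Fp)[q,t,\theta]$, of degree $p|a|$ and additive in $a$, which commute with $\nabla$ and satisfy
\[
\Sigma_{a}(1)=QSt(a),\qquad\Sigma_{a}\Sigma_{a'}=\Sigma_{a*a'},\qquad\Sigma_{qa}=q^{p}\Sigma_{a}.
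\]
At $t=\theta=0$, $\Sigma_{a}$ equals $(a*)^{p}$. At $q=0$, it is the cup product with the classical Steenrod power of $a$, which is $h^{p}-t^{p-1}h$ for $a=h$.
\end{theorem}
Let $\Psi=y(\nabla)$ be the $p$-curvature of $\nabla$. It is linear over $\Fp[q,t]$ by (\ref{shift}), because $y(x+t)=y(x)$. The next lemma is a special case of the relation between $\Sigma_{h}$ and the $p$-curvature found by Lee \cite{Lee} (see also \cite{Ch}). We include the short proof.
\begin{lem}\label{curv}
$\Sigma_{h}=\Psi$ on $V[q,t]$.
\end{lem}
{\it proof)}
The difference is a map from $V[q,t]$ to $H^{*}(X;\Fp)[q,t,\theta]$ of degree $2p$. It commutes with $\nabla$, and it vanishes both at $q=0$ and at $t=\theta=0$. Suppose that it is non-zero, and let $q^{i}T$ $(i\geq1)$ be its lowest term in $q$. Then $itT+[h\cup,T]=0$. The operator $[h\cup,\cdot\,]$ is nilpotent, so $p$ divides $i$ and $T$ commutes with $h\cup$. Now $T(1)$ has degree $2p-2ri\leq0$ and lies in the ideal $(t,\theta)$, so $T(1)=0$. Hence $T(h^{j})=0$ for all $j$, which is a contradiction. Q.E.D.

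\medskip\noindent
{\bf Proof of Theorem \ref{ci})}
Since $\Psi$ preserves $V[q,t]$, (\ref{poly}) and Lemma \ref{curv} give
\begin{equation}
QSt(h^{n})=\Psi^{n}1-\kappa q^{p}\Psi^{n-r}1.
\label{qst}
\end{equation}
By induction on $k$, (\ref{shift}) and (\ref{ode}) give
\begin{equation}
\prod_{i=0}^{k-1}(\nabla-it)^{n+1}1=q^{k}\prod_{i=0}^{k-1}Q(\nabla+it)1.
\label{ind}
\end{equation}
We have $\Psi^{n}=b(\nabla-t)^{n}\nabla^{n}$ and $b(-t)=-t^{p-1}$. Using in turn (\ref{pt}), (\ref{ind}) with $k=p-1$, and (\ref{norm}), we obtain
\begin{eqnarray*}
\Psi^{n}1-(-1)^{n}t^{N}h^{n}
&=&q\,R(\nabla)\,b(\nabla)^{n+1}1\\
&=&q^{p}R(\nabla+(p-1)t)\prod_{i=0}^{p-2}Q(\nabla+it)1\\
&=&q^{p}\Psi^{p-1}\prod_{i=0}^{p-1}R(\nabla+it)1\\
&=&\kappa q^{p}\Psi^{n-r}1.
\end{eqnarray*}
Comparison with (\ref{qst}) gives $QSt(h^{n})=(-1)^{n}t^{N}h^{n}$. Since $h^{n}=D\mu$ and $D$ is invertible modulo $p$, this and Lemma \ref{flat} prove (\ref{cl}).

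The manifold $X$ is positive monotone. By Theorem \ref{main}, $\Hamb(X)$ has no element of order $p$. By (T), $\Ham(X)$ has no element of any other prime order. Hence $\Ham(X)$ is torsion-free. Q.E.D.

\medskip\noindent
{\bf Proof of Theorem \ref{hyp})}
If $d=1$ or $d=2$, the group $SU(n+1)$ or $SO(n+2)$ acts non-trivially on $X$ by Hamiltonian diffeomorphisms, so there is torsion. If $d\geq n+2$, $X$ is aspherical, Calabi--Yau or negative monotone, and the claim is due to \cite{P} and \cite{AS}. In the remaining range $3\leq d\leq n+1$, we apply Theorem \ref{ci} with a prime divisor $p$ of $d-1$. Q.E.D.

\end{document}
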